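\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,23cm}]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{Theorem}
\newenvironment{named}[1]{\renewcommand\theoremname{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\AA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\KK{\mathbb{K}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
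\newcommand\Gm{\mathbb{G}_m}
\newcommand\kk{\Bbbk}
\newcommand\cO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newcommand\eps{\varepsilon}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Frac{\operatorname{Frac}}

\begin{document}

\title{Rational curves with few ends on open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth quasi-projective complex varieties are covered by
images of the multiplicative group. If $U=X\setminus D$ with $X$ smooth
projective and $D$ a simple normal crossings divisor, this happens if and only
if $K_X+tD$ fails to be pseudo-effective for every $t<1$. More generally,
failure for a single $t\in(0,1]$ implies that $U$ is covered by rational curves
with fewer than $2+c_n(1/t-1)$ points at infinity, where $c_n$ depends only on
$n=\dim U$.

The main tool is a pruning procedure, which removes any chosen set of bubbles
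from a degenerating rational curve through a very general point and leaves the
other bubbles intact.

As an application, every log canonical place of a log Calabi--Yau pair is an end
of a covering family of $\Gm$-curves in the smooth interior. If the boundary is
maximal, two general points are joined by a chain of $n$ such curves.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complex projective manifold is covered by rational curves precisely when its
canonical class is not pseudo-effective \cite{MM}, \cite{BDPP}. On an open
variety $U=X\setminus D$, with $X$ smooth projective and $D$ a simple normal
crossings divisor, a rational curve $f:\PP^1\to X$ has a further invariant,
namely the number of its \emph{ends}, the points of $f^{-1}(D)$. Keel and
McKernan \cite{KM} studied covering families with one or two ends, mainly on
surfaces. The case of one end has recently been settled in all dimensions by
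Chen and Tseng \cite{CT}: such a family exists precisely when $K_X+D$ is not
pseudo-effective.

\subsection{Scope and motivation}
In this paper we settle the case of two ends, and we give a uniform bound for the
number of ends in general. Following \cite{Mc}, call $U$ \emph{$r$-uniruled} if
a very general point lies on a rational curve with at most $r$ ends. Thus $U$ is
$2$-uniruled if it is covered by \emph{$\Gm$-curves}, that is, by non-constant
morphisms $\Gm\to U$. We then also say that $U$ is \emph{$\Gm$-uniruled}.

There are two reasons to single out $r=2$. First, it is the largest number of
ends for which a rational curve is not hyperbolic. Second, it is the smallest
number possible for a covering family on a log Calabi--Yau variety, where counts
of such curves give the trace pairing of the mirror algebra
\cite[\S0.4]{GHK}, \cite{KY}. The logarithmic Kodaira dimension does not decide
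the question. It vanishes both for $\Gm^2$ and for the complement of a point in
an abelian surface, and the latter contains no $\Gm$-curve.

The natural approach is to move a rational curve until some of its ends collide.
A simple example shows the difficulty. Let $X$ be the blow-up of $\PP^2$ at a
point and $D$ the exceptional curve. A general line through $x\in U$ has no
ends. It degenerates to the union of $D$ and a fiber of $X\to\PP^1$, and the
component through $x$ now has an end. In general, every bubble that falls into
$D$ can create a new end in this way, and there is no bound on the number of
bubbles. Such bubbles must be expected whenever $D$ contains exceptional
divisors, in particular when $U$ is the smooth locus of a singular variety.

\subsection{Main features of the method}
Our first ingredient removes this difficulty. Consider a degenerating family of
rational curves through a very general point $x$. We show that one can delete any
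chosen set of bubbles, and obtain a new family which near each of the remaining
bubbles is isomorphic to the old one (Theorem~\ref{thm:pruning}). We call this
\emph{pruning}. We prune the bubbles that carry ends of the nearby curves, so
that colliding ends become a single end. We keep all other bubbles, and the new
ends they create disappear again on the generic fiber.

No obstruction theory of the bubbles enters. Since $x$ is very general, its
coordinates are algebraically independent over a field of definition of $X$.
Derivations of $\CC$ therefore move $x$ in all directions, and they move any
curve through $x$ together with its bubbles. Taylor's formula turns these
derivations into automorphisms, and the gluing problem becomes a decomposition
into partial fractions.

The second ingredient forces the ends to collide. Place $x$ at $\infty\in\PP^1$.
The positions of the ends and the Taylor coefficients of the curve at $\infty$
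all have positive weight under rescaling of $\AA^1$. Collisions are thus cut out
by homogeneous equations on a cone, and a dimension count produces them
(Proposition~\ref{prop:collision}).

Together these two ingredients reduce the problem to finding a free rational
curve on $X$ of small degree with respect to $K_X+D$. We obtain one from the
minimal model program and Xu's theorem on free curves in the smooth locus of a
klt Fano variety \cite{Xu}.

\subsection{Statements of main results}
Let $U=X\setminus D$ be as above and $n=\dim X$. We make no positivity assumption
on $D$. The following statement combines Theorem~\ref{thm:bound} and
Corollary~\ref{cor:Gm}.

\begin{named}{Theorem~A}
The variety $U$ is $\Gm$-uniruled if and only if $K_X+tD$ is not
pseudo-effective for any $t<1$.

Moreover, there is a constant $c_n$, depending only on $n$, with the following
property. If $K_X+tD$ is not pseudo-effective for some $t\in(0,1]$, then $U$ is
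$r$-uniruled for an integer
\[
r<2+c_n\Big(\frac1t-1\Big).
\]
\end{named}

For $t=1$ the bound is the theorem of Chen and Tseng. For $t<1$ it also applies
to varieties of log general type, and the linear growth in $1/t$ is optimal
(Example~\ref{ex:sharp}). Theorem~A rests on an exact numerical formula for the
least number of ends, proved as Theorem~\ref{thm:ends}.

\begin{named}{Theorem~B}
Let $r\ge1$. Then $U$ is $r$-uniruled if and only if $X$ contains a free
rational curve $C$ with $(K_X+D)\cdot C\le r-2$.
\end{named}

We next apply the method to log Calabi--Yau pairs, whose compactifications are
in general singular. The following theorem summarizes
Proposition~\ref{prop:nonklt} and Theorem~\ref{thm:place}.

\begin{named}{Theorem~C}
Let $Y$ be a normal projective variety and $B$ a reduced divisor, possibly zero,
such that $K_Y+B$ is $\QQ$-Cartier and numerically trivial. Put
$U=Y_{\mathrm{reg}}\setminus B$. Then $U$ is $\Gm$-uniruled if and only if
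$(Y,B)$ is not klt.

If $(Y,B)$ is log canonical and $E$ is any divisor over $Y$ of log discrepancy
zero, then $U$ is covered by a family of $\Gm$-curves whose general member, at one
of its ends, meets $E$ transversely in a general point.
\end{named}

A log canonical pair $(Y,B)$ has \emph{maximal boundary} if on some log
resolution $n$ divisors of log discrepancy zero meet in a point. Our last result
is Theorem~\ref{thm:chains}.

\begin{named}{Theorem~D}
If the pair $(Y,B)$ of Theorem~C is log canonical with maximal boundary, then two
general points of $U$ are joined by a chain of $n$ $\Gm$-curves in $U$.
\end{named}

\subsection{Organization of the paper}
\S\ref{sec:generic} introduces generic points and the associated derivations, and
bounds the number of ends from below. \S\ref{sec:pruning} develops pruning.
\S\ref{sec:merging} produces collisions of ends and proves Theorem~B. These three
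sections use only standard facts on rational curves and stable maps.
\S\ref{sec:mmp} brings in the minimal model program and proves Theorem~A. The
results quoted for this purpose are stated in \S\ref{ss:quoted}. Finally,
\S\ref{sec:CY} treats log Calabi--Yau pairs and proves Theorems~C and~D.

\subsection{Relation to other work}
The closest earlier result is due to Keel and McKernan \cite[Cor.\,5.4]{KM}. They
show that if $X$ is smooth and uniruled and $-(K_X+D)$ is pseudo-effective, then a
general point lies on a rational curve meeting $D$ at most twice. They work with
curves of minimal degree through that point, for which no bubbles occur, and
\S\ref{sec:merging} builds on this idea. Their hypothesis fails for a resolution
of a log canonical Calabi--Yau pair as soon as one boundary divisor has positive
log discrepancy. They also treat singular surfaces with numerically trivial log
canonical class; see the account in \cite[Thms.\,1.40 and~1.41]{KS}. To our
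knowledge, no criterion for $\Gm$-uniruledness of open varieties of arbitrary
dimension, and no bound as in Theorem~A for $t<1$, has appeared before.

The theorem of Chen and Tseng \cite{CT} proves the logarithmic bend-and-break
conjecture of \cite{KM}. It starts from a curve of strictly negative degree with
respect to $K_X+D$, and no covering family has this property in the cases of
interest here. Xu's theorem \cite{Xu} is deduced from theirs. Our Theorems~A, C
and~D use Xu's theorem, so we claim no new proof of the case $t=1$. Theorem~B is
independent of both preprints.

J.~Xu and Z.~Xu \cite{XX} glue local degenerations into very free curves, by a
different method that blows up a graph. They also report on an unpublished
local--global principle for deformations due to Starr and Tian. The
algebraization step in Theorem~\ref{thm:pruning} is an elementary case of
patching, for which see \cite{HH}. The positivity used in
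Proposition~\ref{prop:collision} is of the same kind as in Kebekus's finiteness
theorem for the tangent map \cite{Ke}. The use of ACC theorems at a
pseudo-effective threshold in Proposition~\ref{prop:free} follows \cite{DHP} and
\cite{Go}. For affine log Calabi--Yau varieties containing a torus, Keel and Yu
\cite{KY} count rational curves with prescribed ends and prove that the resulting
pairing is non-degenerate.

\subsection{Conventions}
We work over $\CC$. Throughout, $X$ is a smooth connected projective variety of
dimension $n\ge1$, $D$ is a reduced simple normal crossings divisor, and
$U=X\setminus D$. A \emph{rational curve} is a non-constant morphism
$f:\PP^1\to X$, and $L\cdot f$ denotes $\deg f^*L$. Ends are defined when $f$
meets $U$. The curve is \emph{free} if $f^*T_X$ is globally generated. In this
case $-K_X\cdot f\ge2$, the deformations of $f$ cover a dense open set, and a
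general deformation avoids any given closed subset of codimension at least two
\cite[II.3]{Ko}. We write $z$ for the coordinate on
$\AA^1=\PP^1\setminus\{\infty\}$, and put $\Lambda=\CC[[\eps]]$ and
$\KK=\CC((\eps))$. After a finite extension of $\KK$ we keep the same notation.

\section{Rational curves through a generic point}
\label{sec:generic}

\subsection{Generic points and derivations}
Fix an embedding $X\subseteq\PP^N$ and a countable algebraically closed subfield
$\kk\subset\CC$ over which the following are defined: the subvariety $X$, the
components of $D$, and a set of effective divisors spanning $N^1(X)$.

\begin{definition}
A point $x\in X(\CC)$ is \emph{generic} if it lies in no proper closed subset
defined over $\kk$.
\end{definition}

A very general point is generic. We use the following two standard observations
throughout.

\begin{remark}
\label{rem:spread}
(1) A rational curve through a generic point is defined, together with its ends,
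over a finitely generated $\kk$-algebra. It therefore belongs to a dominant family
$M\times\PP^1\to X$, with $M$ a smooth variety, in which the number of ends and
the multiplicities of the components of $D$ at the ends are constant. In
particular, $U$ is $r$-uniruled if and only if some generic point lies on a
rational curve with at most $r$ ends.

(2) Rational curves with $f(\infty)=x$, of given numerical class and with given
multiplicities at an ordered set of ends, are parametrized by a scheme of finite
type over $\CC$. If one exists over $\KK$, then one exists over $\CC$.
\end{remark}

Let $x$ be generic and let $u_1,\ldots,u_n$ be a transcendence basis of $\kk(X)$.
The numbers $u_i(x)$ are algebraically independent over $\kk$. Extending them to
a transcendence basis of $\CC$ over $\kk$, we obtain commuting $\kk$-derivations
\[
\partial_1,\ldots,\partial_n:\CC\longrightarrow\CC,\qquad
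\partial_l\big(u_i(x)\big)=\delta_{il}.
\]
We extend them to derivations of $\cO_{\PP^1}$ by $\partial_lz=0$.

Let $f:\PP^1\to X$ be a morphism, possibly constant, with $f(\infty)=x$. Applying
$\partial_l$ to the pull-backs of functions defined over $\kk$ gives a section
$\partial_lf\in H^0(\PP^1,f^*T_X)$. At $\infty$ these sections are dual to
$du_1,\ldots,du_n$. Hence
\begin{equation}
\label{eq:basis}
\text{$\partial_1f,\ldots,\partial_nf$ form a basis of $f^*T_X$ over $\CC(z)$.}
\end{equation}

\subsection{The lower bound for the number of ends}
The inequality in the next proposition is well known. We also need the case of
equality.

\begin{proposition}
\label{prop:lower}
Let $f$ be a rational curve with $r$ ends and with $f(\infty)=x$ generic. Then
$f$ is free and
\[
(K_X+D)\cdot f\le r-2.
\]
Suppose that equality holds, that $f^*D$ has multiplicity one at an end $b$, and
that $E$ is the component of $D$ containing $f(b)$. Then $f(b)$ lies in no proper
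closed subset of $E$ defined over $\kk$.
\end{proposition}

\begin{proof}
By \eqref{eq:basis}, $f^*T_X$ has no summand of negative degree, so $f$ is free.
After renumbering,
\[
\sigma=\partial_1f\wedge\cdots\wedge\partial_{n-1}f\wedge df
\]
is nonzero. We claim that $\sigma$ is a regular section of the line bundle
\[
\textstyle
\bigwedge^nf^*T_X(-\log D)\otimes\omega_{\PP^1}\big(f^{-1}(D)_{\mathrm{red}}\big),
\]
whose degree is $r-2-(K_X+D)\cdot f$. This is clear away from the ends.

Near an end $b$ we may replace $\partial_l$ by
$\tilde\partial_l=\partial_l+(\partial_lb)\frac{d}{dz}$ without changing $\sigma$.
The derivations $\tilde\partial_l$ and $(z-b)\frac d{dz}$ preserve the ideal
$(z-b)$. A local equation of a component of $D$ pulls back to a unit times a power
of $z-b$. Thus $\tilde\partial_lf$ and $(z-b)f'$ are local sections of
$f^*T_X(-\log D)$. Since $df=(z-b)f'\cdot dz/(z-b)$, the claim and the inequality
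follow.

If equality holds, then $\sigma$ vanishes nowhere. So
$\tilde\partial_1f,\ldots,\tilde\partial_{n-1}f,(z-b)f'$ form a basis of
$f^*T_X(-\log D)$ at $b$. In the situation of the statement, $f(b)$ lies on no
other component of $D$, and the image of $T_X(-\log D)$ in $T_{f(b)}X$ is
$T_{f(b)}E$. The last basis vector maps to zero. Hence the vectors
$(\tilde\partial_lf)(b)=\partial_l(f(b))$ span $T_{f(b)}E$. They are tangent to
the smallest $\kk$-subvariety containing $f(b)$, which is smooth at $f(b)$. This
subvariety is therefore $E$.
\end{proof}

\section{Pruning}
\label{sec:pruning}

In this section we fix a generic point $x\in X$.

\subsection{Definitions}

\begin{definition}
A \emph{degeneration} is a morphism $g:\PP^1_\KK\to X$ with $g(\infty)=x$, such
that the induced rational map $\PP^1_\Lambda\dashrightarrow X$ is regular at the
point $\infty$ of the special fiber. Its \emph{reduction} is the morphism
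$\bar g:\PP^1\to X$, possibly constant, induced on the special fiber. The finitely
many points of indeterminacy are the \emph{bubble points} of $g$.
\end{definition}

We also regard $\bar g$ as a degeneration, independent of $\eps$. For
$p\in\AA^1(\CC)$ put
\[
A_p=\CC[[z-p,\eps]],
\]
and denote by $g_p\in X(\Frac A_p)$ the point defined by $g$.

\begin{definition}
A ring automorphism of $A_p$ is \emph{admissible} if it fixes $\eps$ and every
element of $\kk$, and is the identity modulo $\eps$.
\end{definition}

An admissible automorphism need not be $\CC$-linear. It nevertheless acts on
$X(\Frac A_p)$ through homogeneous coordinates, because $X$ is defined over $\kk$.

\subsection{Taylor automorphisms}
Let $R$ be one of the rings $\CC[[z-p]]$, $\CC((z-p))$ or $\cO(V)$, for
$V\subset\PP^1$ an affine open set. The derivations $\partial_l$ act on $R$. On
series they act by continuity, with $\partial_l(z-p)=-\partial_lp$. We let them
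act on $R[[\eps]]$ coefficientwise. For $\alpha\in(\eps R[[\eps]])^n$ define
\[
T_\alpha(h)=\sum_{I\in\NN^n}\frac{\alpha^I}{I!}\,\partial^Ih,
\qquad h\in R[[\eps]].
\]
By the Leibniz rule, $T_\alpha$ is a ring homomorphism. It fixes $\kk$ and $\eps$
and is the identity modulo $\eps$, so it is an automorphism. In particular, it is
admissible when $R=\CC[[z-p]]$. The construction is compatible with the inclusions
among the rings $R$. For $m\ge1$ and $\gamma\in R^n$ we have
\begin{equation}
\label{eq:variation}
T_{\alpha+\eps^m\gamma}(h)\equiv T_\alpha(h)+\eps^m\sum_l\gamma_l\,\partial_lh
\pmod{\eps^{m+1}}.
\end{equation}

\subsection{The pruning theorem}

\begin{theorem}
\label{thm:pruning}
Let $g$ be a degeneration and $S\subset\AA^1(\CC)$ a finite set. Then there are a
degeneration $f$ with $\bar f=\bar g$ and, for each $p\in\AA^1(\CC)$, an
admissible automorphism $T_p$ of $A_p$, such that
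\[
f_p=\begin{cases}T_p(\bar g_p),&p\in S,\\ T_p(g_p),&p\notin S.\end{cases}
\]
\end{theorem}

We say that $f$ is obtained by \emph{pruning $g$ at $S$}.

\begin{proof}
Choose a non-empty finite set $P\subset\AA^1(\CC)$ containing $S$ and all bubble
points, and put $V=\PP^1\setminus P$. Since $g$ is regular along $V$, it is given
by a vector $\mathbf g\in\cO(V)[[\eps]]^{N+1}$ whose entries generate the unit
ideal. For $p\in P$ let $\mathbf h_p\in A_p^{N+1}$ be homogeneous coordinates, not
all divisible by $\eps$, for $\bar g_p$ if $p\in S$ and for $g_p$ otherwise. Over
the discrete valuation ring
\[
B_p=\CC((z-p))[[\eps]]
\]
both $\mathbf g$ and $\mathbf h_p$ define points $[\mathbf g],[\mathbf h_p]$ of
$X$. Modulo $\eps$ both points equal $\bar g$.
\smallskip

\noindent
\textsc{Step~1. Formal gluing.}
We construct $\alpha_0\in(\eps\cO(V)[[\eps]])^n$, vanishing at $z=\infty$, and
$\alpha_p\in(\eps A_p)^n$ for $p\in P$, such that
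\begin{equation}
\label{eq:glue}
[T_{\alpha_p}\mathbf h_p]=[T_{\alpha_0}\mathbf g]\quad\text{in }X(B_p)
\text{ for all }p\in P.
\end{equation}
Here the index $0$ is a symbol, not a point of $P$. The zero vectors solve
\eqref{eq:glue} modulo $\eps$. Suppose we have a solution modulo $\eps^m$. Modulo
$\eps^{m+1}$, the left-hand side differs from the right-hand side by $\eps^m$ times
an element of $\bar g^*T_X\otimes\CC((z-p))$. By \eqref{eq:basis} this element has
the form
\[
\sum_l\gamma_{p,l}\,\partial_l\bar g,\qquad\gamma_p\in\CC((z-p))^n.
\]
Let $\gamma_0\in\cO(V)^n$ be the sum of the principal parts of the $\gamma_p$.
Then $\gamma_0(\infty)=0$, and $\gamma_0-\gamma_p\in\CC[[z-p]]^n$ for each
$p\in P$. Replace
\[
\alpha_0\ \text{ by }\ \alpha_0+\eps^m\gamma_0,\qquad
\alpha_p\ \text{ by }\ \alpha_p+\eps^m(\gamma_0-\gamma_p).
\]
By \eqref{eq:variation}, this changes $\gamma_p$ to
$\gamma_p+(\gamma_0-\gamma_p)-\gamma_0=0$. Thus \eqref{eq:glue} holds modulo
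$\eps^{m+1}$, and we pass to the limit.
\smallskip

\noindent
\textsc{Step~2. Algebraization.}
By \eqref{eq:glue} there are units $w_p\in B_p^\times$ with
$T_{\alpha_0}\mathbf g=w_p\,T_{\alpha_p}\mathbf h_p$. Write
\[
w_p=(z-p)^{-m_p}\,v_p\exp(\ell_p),\qquad
m_p\in\ZZ,\quad v_p\in\CC[[z-p]]^\times,\quad\ell_p\in\eps B_p.
\]
Let $\ell_0\in\eps\cO(V)[[\eps]]$ be the sum of the principal parts of the
$\ell_p$, taken for each power of $\eps$ separately. The vector
\[
\mathbf f=\exp(-\ell_0)\,T_{\alpha_0}\mathbf g\in\cO(V)[[\eps]]^{N+1}
\]
then satisfies
\begin{equation}
\label{eq:local}
(z-p)^{m_p}\,\mathbf f=v_p\exp(\ell_p-\ell_0)\,T_{\alpha_p}\mathbf h_p,
\qquad v_p\exp(\ell_p-\ell_0)\in A_p^\times.
\end{equation}
So the coefficient of every power of $\eps$ in $\mathbf f$ has entries in the
finite-dimensional space $H^0\big(\PP^1,\cO(\sum m_p\,p)\big)$. The entries of
$\mathbf f$ therefore lie in $\KK(z)$ and define a morphism
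$f:\PP^1_\KK\to\PP^N$. It factors through $X$, because $T_{\alpha_0}$ preserves
equations with coefficients in $\kk$.
\smallskip

\noindent
\textsc{Step~3. Verifying the properties.}
Modulo $\eps$ we have $\mathbf f\equiv\mathbf g$. Thus $f$ is regular along $V$ on
the special fiber, and $\bar f=\bar g$. As $\alpha_0$ and $\ell_0$ vanish at
$\infty$, we have $\mathbf f(\infty)=\mathbf g(\infty)$, so $f(\infty)=x$. For
$p\in P$ take $T_p=T_{\alpha_p}$ and use \eqref{eq:local}. For $p\notin P$ take
$T_p=T_{\alpha_0}$, acting on $A_p$.
\end{proof}

\subsection{The effect on degrees and ends}
Let $L$ be an effective divisor on $X$ defined over $\kk$, and $g$ a degeneration.
Since $x\notin L$, the pull-back $g^*L$ extends to an effective divisor on
$\PP^1_\Lambda$ which is flat over $\Lambda$ and disjoint from the section
$\infty$. Denote by $\mu_p(g,L)$ the multiplicity of its special fiber at $p$.
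Then
\[
L\cdot g=\sum_{p\in\AA^1(\CC)}\mu_p(g,L).
\]

\begin{corollary}
\label{cor:pruning}
Let $f$ be obtained by pruning $g$ at $S$.
\begin{enumerate}
\item
We have $\mu_p(f,L)=\mu_p(\bar g,L)$ for $p\in S$, and $\mu_p(f,L)=\mu_p(g,L)$
for $p\notin S$.
\item
For $p\in S$, at most one end of $f$ specializes to $p$.
\item
Suppose that the ends of $g$ are defined over $\KK$. For $p\notin S$, the ends of
$f$ specializing to $p$ are in bijection with those of $g$, and each component of
$D$ has the same multiplicity at corresponding ends.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $L$ is defined over $\kk$, the automorphism $T_p$ takes an equation in $A_p$
for $\bar g^*L$, respectively $g^*L$, to an equation for $f^*L$. As $T_p$ is the
identity modulo $\eps$, this gives (1).

Let $b\in\Lambda$ with $b\equiv p\bmod\eps$. By Weierstrass preparation,
$T_p(z-b)$ is a unit times $z-b'$ for a unique $b'\in\Lambda$. The map
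$b\mapsto b'$ is injective because $T_p$ is an automorphism. This gives (3).
Finally, $\bar g^*D$ is defined in $A_p$ by a power of $z-p$, which gives (2).
\end{proof}

\section{Merging ends}
\label{sec:merging}

\subsection{Indecomposable classes}
Let $x$ be a generic point, and let $\mathcal N_x\subset N_1(X)$ be the set of
classes of rational curves through $x$.

\begin{definition}
A class $\beta\in\mathcal N_x$ is \emph{indecomposable} if it is not a sum of two
or more elements of $\mathcal N_x$.
\end{definition}

By induction on the degree, every element of $\mathcal N_x$ is a sum of
indecomposable classes. Curves of indecomposable class may well break. Pruning
shows that they cannot break at $x$.

\begin{lemma}
\label{lem:indec}
Let $g:\PP^1_\KK\to X$ have indecomposable class $\beta$, with $g(\infty)=x$. After
a finite extension of $\KK$ and an affine change of the coordinate $z$, the map $g$
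is a degeneration with non-constant reduction.
\end{lemma}

\begin{proof}
After a finite extension, $(\PP^1_\KK,\infty,g)$ extends to a one-pointed stable
map $\cC\to X$ over $\Lambda$. Let $C_0$ be the component of the special fiber
containing the marked point. The line bundle of the marked section defines a
morphism $\cC\to\PP^1_\Lambda$ which contracts all other components and is an
isomorphism away from them. Choose the coordinate so that the marked section maps
to $\infty$. Then $g$ is a degeneration, and $\bar g$ is the restriction of the
stable map to $C_0$.

Suppose $\bar g$ is constant. By stability, $C_0$ contains nodes
$p_1,\ldots,p_s$ with $s\ge2$, and the map is non-constant on the tree attached at
each $p_i$. So the $p_i$ are exactly the bubble points of $g$. Let $f_i$ be
obtained by pruning $g$ at all bubble points except $p_i$.

Let $L$ be an effective divisor defined over $\kk$. Then $\bar g^*L=0$, and
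$\mu_p(g,L)=0$ unless $p$ is a bubble point. Corollary~\ref{cor:pruning},(1) gives
\[
L\cdot f_i=\mu_{p_i}(g,L),\qquad\sum_iL\cdot f_i=L\cdot\beta.
\]
If $L$ is a hyperplane section, then $g^*L$ passes through every bubble point, so
each $f_i$ is non-constant. By Remark~\ref{rem:spread},(2), the classes of the
$f_i$ lie in $\mathcal N_x$. Their sum is $\beta$, a contradiction.
\end{proof}

\subsection{Collisions}
Let $\beta\in\mathcal N_x$ be indecomposable, and put
\[
a=-K_X\cdot\beta,\qquad m=D\cdot\beta.
\]
By Proposition~\ref{prop:lower}, $a\ge2$. Assume $m\ge1$. Choose a list
$E_1,\ldots,E_m$ of components of $D$, in any order, in which each component $E$
appears $E\cdot\beta$ times.

\begin{proposition}
\label{prop:collision}
Let $j=\min(m,a-1)$. There are a degeneration $g$ of class $\beta$ with
non-constant reduction, and elements $b_1,\ldots,b_m\in\Lambda$, such that
\begin{equation}
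\label{eq:ends}
g^*E=\sum_{i:\,E_i=E}[b_i]\quad\text{for every component $E$ of $D$,}
\end{equation}
and $b_1\equiv\cdots\equiv b_j\equiv0\bmod\eps$.
\end{proposition}

\begin{proof}
\textsc{Step~1. A cone of curves.}
The scheme of morphisms $g:\PP^1\to X$ of class $\beta$ with $g(\infty)=x$ is
non-empty, and has dimension at least $\chi(g^*T_X(-1))=a$ at each point
\cite[II.1.7]{Ko}. The tuples $(g,b_1,\ldots,b_m)$ with $b_i\in\AA^1$ satisfying
\eqref{eq:ends} form a finite surjective cover of it. Translations of $z$ act
freely on this cover, with slice $b_1=0$. Let $Z$ be an irreducible component of
the slice with $\dim Z\ge a-1$. The group $\Gm$ acts on $Z$ by
\[
\lambda\cdot\big(g(z),(b_i)\big)=\big(g(z/\lambda),(\lambda b_i)\big).
\]

Choose affine coordinates $y_1,\ldots,y_N$ on $\PP^N$ centered at $x$, and let $d$
be the degree of $\beta$ in $\PP^N$. Expand
$y_\nu\circ g=\sum_{q\ge1}c_{\nu,q}\,z^{-q}$ at $\infty$, and define a morphism to
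affine space by
\[
\theta=\big(b_2,\ldots,b_m,\ (c_{\nu,q})_{1\le\nu\le N,\,1\le q\le2d}\big).
\]
A rational function of degree at most $d$ is determined by its first $2d+1$ Taylor
coefficients. Thus $\theta$ is injective on $Z$. It is equivariant if $b_i$ has
weight $1$ and $c_{\nu,q}$ has weight $q$. All weights are positive, so the closure
$\overline Z$ of $\theta(Z)$ contains the origin. The $j-1\le a-2$ equations
\[
b_2=\cdots=b_j=0
\]
therefore define a subset of $\overline Z$ of positive dimension. Choose a point
$\zeta\ne0$ in it.
\smallskip

\noindent
\textsc{Step~2. The degeneration.}
Choose $(g,b)\in Z(\KK)$ such that $\theta(g,b)$ has coordinates in $\Lambda$ and
reduces to $\zeta$. By Lemma~\ref{lem:indec}, after a finite extension there is a
coordinate $z'=\lambda z+\lambda'$ in which $g$ is a degeneration with
non-constant reduction. In this coordinate no end specializes to $\infty$. In
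particular $\lambda'=\lambda b_1+\lambda'\in\Lambda$, and we may assume
$\lambda'=0$.

The tuple $\theta$ computed in the coordinate $z'$ is $\lambda\cdot\theta(g,b)$.
Its entries lie in $\Lambda$, and its Taylor coefficients reduce to those of a
non-constant map of degree at most $d$. So it is nonzero modulo $\eps$. Both
$\theta(g,b)$ and $\lambda\cdot\theta(g,b)$ are thus integral with nonzero
reduction. As the weights are positive, $\lambda\in\Lambda^\times$. Hence $g$ is a
degeneration with non-constant reduction already in the coordinate $z$. The
congruences for the $b_i$ hold by the choice of $\zeta$.
\end{proof}

\subsection{The least number of ends}

\begin{theorem}
\label{thm:ends}
Let $r\ge1$. Then $U$ is $r$-uniruled if and only if there is a free rational
curve $C$ on $X$ with $(K_X+D)\cdot C\le r-2$.
\end{theorem}

\begin{proof}
The condition is necessary by Proposition~\ref{prop:lower}.

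Conversely, some deformation of $C$ passes through a generic point $x$. Write its
class as a sum of indecomposable elements of $\mathcal N_x$. If all summands had
$(K_X+D)$-degree at least $r-1\ge0$, then so would their sum. Hence there is an
indecomposable $\beta$ with
\[
m-a=(K_X+D)\cdot\beta\le r-2.
\]
If $m=0$, a curve of class $\beta$ through $x$ has no ends, and we are done.
Otherwise take $g$ and $b_i$ from Proposition~\ref{prop:collision}, and let $S$ be
the set of reductions of the $b_i$. Then
\[
|S|\le m-j+1=\max(1,\,m-a+2)\le r.
\]
Prune $g$ at $S$. The resulting map $f$ is non-constant because $\bar f=\bar g$
is. By Corollary~\ref{cor:pruning}, every end of $f$ specializes to a point of
$S$, and at most one end specializes to each such point. So $f$ has at most $r$
ends, and Remark~\ref{rem:spread} finishes the proof.
\end{proof}

\section{Free curves of small logarithmic degree}
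\label{sec:mmp}

\subsection{Results from birational geometry}
\label{ss:quoted}
We use the following four results. A Fano variety is a normal projective variety
of positive dimension with ample $\QQ$-Cartier anticanonical divisor.

\begin{enumerate}
\item[(I)]
\cite[Cor.\,1.3.3]{BCHM} If $(X,\Delta)$ is a projective $\QQ$-factorial dlt pair
and $K_X+\Delta$ is not pseudo-effective, then a $(K_X+\Delta)$-minimal model
program with scaling of an ample divisor ends with a Mori fiber space. The
reference treats klt pairs. The dlt case follows by adding a small multiple of the
scaling divisor.
\item[(II)]
\cite[Thm.\,1.1]{Xu} The smooth locus of a klt Fano variety contains a free
rational curve.
\item[(III)]
\cite[Thms.\,1.1 and~1.5]{HMX} Fix a dimension and a set of coefficients
satisfying the descending chain condition. Then the corresponding log canonical
thresholds satisfy the ascending chain condition. Moreover, only finitely many of
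the coefficients occur in projective log canonical pairs with numerically trivial
log canonical class.
\item[(IV)]
\cite[Thm.\,1.1]{Bi} For $\delta>0$, the Fano varieties of a given dimension with
all log discrepancies at least $\delta$ form a bounded family.
\end{enumerate}

\begin{lemma}
\label{lem:constants}
There are a rational number $\delta_n\in(0,1)$ and a constant $c_n>0$ such that
the following hold for every normal projective variety $F$ of dimension at most
$n$.
\begin{enumerate}
\item
Let $B$ and $E\ne0$ be reduced divisors without common components, with $K_F+B$
and $E$ both $\QQ$-Cartier. If $(F,B+(1-\delta_n)E)$ is log canonical, then
$K_F+B+sE\not\equiv0$ for all $s\in(1-\delta_n,1)$.
\item
If $F$ is Fano with all log discrepancies at least $\delta_n$, then
$F_{\mathrm{reg}}$ contains a free rational curve $C$ with $-K_F\cdot C\le c_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
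By the first part of (III), for small $\delta_n$ the hypothesis in (1) implies
that $(F,B+E)$ is log canonical. If (1) failed for arbitrarily small $\delta_n$,
we would obtain log canonical pairs $(F_i,B_i+s_iE_i)$ with numerically trivial
log canonical class and with $s_i$ strictly increasing. This contradicts the
second part of (III).

By (IV), the varieties in (2) occur as fibers of a projective morphism over a base
of finite type. We may assume that the base is reduced and that they occur over a
dense set of points. Choose such a point in the open set where the base is smooth
and the morphism is flat. The free curve given by (II) lies in the smooth locus of
the morphism. It therefore deforms to free curves of the same anticanonical degree
in the smooth loci of all fibers over a Zariski neighborhood. Noetherian induction
now gives $c_n$.
\end{proof}

\subsection{Curves from Mori fiber spaces}

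\begin{proposition}
\label{prop:free}
Let $0\le\Delta\le D$ be a $\QQ$-divisor such that $K_X+\Delta$ is not
pseudo-effective. Then there is a free rational curve $C$ on $X$ with
$(K_X+\Delta)\cdot C<0$. Moreover:
\begin{enumerate}
\item
If $\Delta=D-\delta_nE$ for a reduced divisor $E\le D$, we may take
$(K_X+D)\cdot C\le0$.
\item
If $\Delta=tD$ with $t\le1-\delta_n$, we may take $-K_X\cdot C\le c_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (I), a $(K_X+\Delta)$-minimal model program $\phi:X\dashrightarrow X'$ ends
with a Mori fiber space $X'\to W$. Let $F$ be a general fiber, and write
$L_F=(\phi_*L)|_F$ for $L$ a combination of $K_X$ and the components of $D$. These
divisors are $\QQ$-Cartier, and they are numerically proportional to an ample
class because $\rho(X'/W)=1$. We have $(K_X)_F=K_F$, the divisor $D_F$ is reduced,
and $(F,\Delta_F)$ is log canonical. Since $X'$ is klt, $-(K_F+\Delta_F)$ is ample
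and $\Delta_F$ is effective, $F$ is a klt Fano variety.

By (II) there is a free rational curve $C'$ in $F_{\mathrm{reg}}$. The morphism
$X'\to W$ is smooth along $F_{\mathrm{reg}}$, so $C'$ is also free in
$X'_{\mathrm{reg}}$. The map $\phi^{-1}$ is an open embedding outside a closed
subset of codimension at least two, which a general deformation of $C'$ avoids. We
obtain a free rational curve $C$ on $X$ with
\[
L\cdot C=L_F\cdot C'
\]
for all $L$ as above. In particular $(K_X+\Delta)\cdot C<0$.

In case (1), suppose that $(K_X+D)\cdot C>0$. Then $E_F\ne0$, and
$K_F+(D-E)_F+sE_F\equiv0$ for some $s\in(1-\delta_n,1)$. This contradicts
Lemma~\ref{lem:constants},(1).

In case (2), all log discrepancies of $(X,\Delta)$ are at least
$1-t\ge\delta_n$. They do not decrease along the minimal model program. So the
same bound holds for $X'$ and for $F$, and we choose $C'$ by
Lemma~\ref{lem:constants},(2).
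\end{proof}

\subsection{The uniform bound}

\begin{theorem}
\label{thm:bound}
If $K_X+tD$ is not pseudo-effective for some $t\in(0,1]$, then $U$ is $r$-uniruled
for an integer $r<2+c_n(1/t-1)$.
\end{theorem}

\begin{proof}
The pseudo-effective cone is closed, and the bound decreases with $t$. So we may
assume that $t$ is rational. In each of the following three cases we apply
Theorem~\ref{thm:ends} to a curve $C$ from Proposition~\ref{prop:free}.

If $t=1$, take $\Delta=D$. Then $(K_X+D)\cdot C\le-1$, and we may take $r=1$.

If $1-\delta_n<t<1$, then $K_X+(1-\delta_n)D$ is not pseudo-effective either. Case
(1) with $E=D$ gives $(K_X+D)\cdot C\le0$, and we may take $r=2$.

If $t\le1-\delta_n$, case (2) gives a curve with $a=-K_X\cdot C\le c_n$ and
$t\,D\cdot C<a$. Hence
\[
(K_X+D)\cdot C<a\Big(\frac1t-1\Big)\le c_n\Big(\frac1t-1\Big),
\]
and we take $r=\max\big(1,(K_X+D)\cdot C+2\big)$.
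\end{proof}

\begin{corollary}
\label{cor:Gm}
The following are equivalent:
\begin{enumerate}
\item $U$ is $\Gm$-uniruled;
\item $K_X+tD$ is not pseudo-effective for any $t<1$;
\item $K_X+(1-\delta_n)D$ is not pseudo-effective.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (1). By Theorem~\ref{thm:ends} there is a free curve $C$ with
$(K_X+D)\cdot C\le0$. For $0\le t<1$ we get
\[
(K_X+tD)\cdot C=(1-t)\,K_X\cdot C+t\,(K_X+D)\cdot C<0.
\]
Since $C$ moves in a covering family, (2) holds for these $t$, and hence also for
$t<0$. Clearly (2) implies (3). Finally, (3) implies (1) by
Proposition~\ref{prop:free},(1) and Theorem~\ref{thm:ends}.
\end{proof}

\begin{example}
\label{ex:sharp}
Let $D\subset\PP^n$ be a smooth hypersurface of degree $d\ge n+1$. Then $K_X+tD$
fails to be pseudo-effective exactly for $t<\tau=(n+1)/d$. By
Theorem~\ref{thm:ends}, the least number of ends of a covering family is
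\[
d-n+1=2+(n+1)\Big(\frac1\tau-1\Big).
\]
So the bound in Theorem~\ref{thm:bound} has the right order of growth, and
necessarily $c_n\ge n+1$.
\end{example}

\section{Log Calabi--Yau pairs}
\label{sec:CY}

Throughout this section, $Y$ is a normal projective variety of dimension $n$, and
$B$ is a reduced divisor with $K_Y+B$ $\QQ$-Cartier and numerically trivial. Put
$U=Y_{\mathrm{reg}}\setminus B$. Let $\pi:X\to Y$ be a projective log resolution
which is an isomorphism over $U$ and for which $D=X\setminus U$ is a simple normal
crossings divisor. Then
\begin{equation}
\label{eq:discrepancy}
K_X+D\equiv\sum_ia_iD_i,
\end{equation}
where the $D_i$ are the components of $D$ and the $a_i$ are their log discrepancies
with respect to $(Y,B)$. Note that $a_i=0$ unless $D_i$ is exceptional.

\subsection{Existence of \texorpdfstring{$\Gm$}{Gm}-curves}
We recall a standard fact.

\begin{lemma}
\label{lem:exceptional}
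A pseudo-effective $\QQ$-divisor $G$ on $X$ with $\pi_*G\le0$ is effective.
\end{lemma}

\begin{proof}
Let $H$ be ample on $Y$, and let $\eta>0$ be rational. The divisor $G+\eta\pi^*H$
is big, hence $\QQ$-linearly equivalent to some $M\ge0$. Then
$M-G\sim_\QQ\eta\pi^*H$ is the pull-back of its push-forward, which is effective.
Thus $M-G\ge0$, and also $M-G\ge-G$. The degree of $M-G$ with respect to a fixed
polarization of $X$ tends to zero with $\eta$. So $G$ has no negative coefficient.
\end{proof}

\begin{proposition}
\label{prop:nonklt}
The variety $U$ is $\Gm$-uniruled if and only if $(Y,B)$ is not klt.
\end{proposition}

\begin{proof}
For rational $t<1$ we have $K_X+tD\equiv\sum(a_i-1+t)D_i$, and the push-forward of
the right-hand side is $(t-1)B\le0$. By Lemma~\ref{lem:exceptional}, this class is
pseudo-effective for some $t<1$ if and only if all $a_i$ are positive, that is, if
and only if $(Y,B)$ is klt. Now apply Corollary~\ref{cor:Gm}.
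\end{proof}

\subsection{Prescribing one end}
From now on we assume that $(Y,B)$ is log canonical. Any given divisor over $Y$ of
log discrepancy zero is a component of $D$ for a suitable choice of $X$.

\begin{theorem}
\label{thm:place}
Let $E$ be a component of $D$ of log discrepancy zero. Then there are a smooth
variety $M$ and a dominant morphism $\Phi:M\times\AA^1\to X$ such that
\[
\Phi^*D=\Phi^*E=M\times\{0\}
\]
as divisors, and $M\times\{0\}$ dominates $E$.
\end{theorem}

\begin{proof}
\textsc{Step~1. Choosing the class.}
By \eqref{eq:discrepancy}, $K_X+D$ is pseudo-effective. So every free curve has
non-negative degree with respect to $K_X+D$, and $U$ is not $1$-uniruled by
Theorem~\ref{thm:ends}. On the other hand, $K_X+D-\delta_nE$ is not
pseudo-effective, by \eqref{eq:discrepancy} and Lemma~\ref{lem:exceptional}.
Proposition~\ref{prop:free},(1) thus gives a free curve $C$ with
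\[
(K_X+D)\cdot C=0,\qquad E\cdot C>0.
\]
Move $C$ so that it passes through a generic point $x$, and write its class as a
sum of indecomposable elements of $\mathcal N_x$. All summands are classes of free
curves by Proposition~\ref{prop:lower}, so all have $(K_X+D)$-degree zero. One of
them, $\beta$, satisfies $E\cdot\beta>0$.
\smallskip

\noindent
\textsc{Step~2. Merging all ends but one.}
In the notation of Proposition~\ref{prop:collision} we have $m=a\ge2$ and $j=m-1$.
Order the list of components so that $E_m=E$. We obtain a degeneration $g$ with
non-constant reduction, whose ends $b_1,\ldots,b_{m-1}$ specialize to $0$. Let $f$
be obtained by pruning $g$ at $\{0\}$.

Since $U$ is not $1$-uniruled, $f$ has at least two ends. By
Corollary~\ref{cor:pruning}, this forces $b_m\not\equiv0\bmod\eps$, and then $f$
has exactly two ends. At the end corresponding to $b_m$, both $f^*D$ and $f^*E$
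have multiplicity one.
\smallskip

\noindent
\textsc{Step~3. The family.}
By Remark~\ref{rem:spread},(2), there is a curve $f$ through $x$ over $\CC$ with
the same properties. Its $(K_X+D)$-degree is non-negative, so equality holds in
Proposition~\ref{prop:lower}. The point where $f$ meets $E$ with multiplicity one
therefore lies in no proper closed subset of $E$ defined over $\kk$. Reparametrize
$f$ so that this end is $0$ and the other end is $\infty$. The family of
Remark~\ref{rem:spread},(1) then restricts to the required morphism $\Phi$.
\end{proof}

\subsection{Maximal boundary}
Assume now that $(Y,B)$ has maximal boundary. Choose $X$ with a point $o$ lying on
$n$ components of $D$ of log discrepancy zero, with local equations
$y_1,\ldots,y_n$. For a primitive vector $w\in\ZZ_{>0}^n$, the monomial valuation
at $o$ with weights $w$ is given by a divisor $E_w$ of log discrepancy zero.
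Theorem~\ref{thm:place} provides a dominant family of $\Gm$-curves
\[
\Phi_w:M_w\times\Gm\longrightarrow U.
\]
A general member $f$ meets $E_w$ transversely in a general point at $z=0$. Hence
\begin{equation}
\label{eq:monomial}
y_i\circ f=e_iz^{w_i}+\text{higher order terms},\qquad e_i\in\CC^\times.
\end{equation}

\begin{lemma}
\label{lem:forms}
For every nonzero rational $1$-form $\xi$ on $X$ there is a $w$ such that
$f^*\xi\ne0$ for a general member $f$ of $\Phi_w$.
\end{lemma}

\begin{proof}
After multiplying $\xi$ by a nonzero rational function, we may expand it at $o$ as
\[
\xi=\sum_{v\in\NN^n}y^v\sum_{i=1}^n\xi_{v,i}\,\frac{dy_i}{y_i},
\qquad\xi_v\in\CC^n.
\]
If $w\in\RR_{>0}^n$ has $\QQ$-linearly independent coordinates, then
$\langle w,v\rangle$ attains its minimum on $\{v\mid\xi_v\ne0\}$ at a single point
$v_0$. The same holds, with the same $v_0$, for all $w$ in a non-empty open cone.
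Choose a primitive integral $w$ in this cone with $\langle w,\xi_{v_0}\rangle\ne0$.
By \eqref{eq:monomial},
\[
f^*\xi=\Big(e^{v_0}\langle w,\xi_{v_0}\rangle\,z^{\langle w,v_0\rangle}
+\text{higher order terms}\Big)\frac{dz}z\ne0,
\]
where $e^{v_0}=\prod_ie_i^{v_{0,i}}$.
\end{proof}

\begin{theorem}
\label{thm:chains}
There is a dense Zariski open subset of $U\times U$ consisting of pairs of points
joined by a chain of $n$ $\Gm$-curves in $U$.
\end{theorem}

\begin{proof}
Let $\Sigma_w$ be the closure, in the projectivized tangent bundle of $U$, of the
set of tangent directions to the members of $\Phi_w$. It is irreducible and
dominates $U$. By Lemma~\ref{lem:forms}, no nonzero rational $1$-form vanishes on
all $\Sigma_w$. Rational $1$-forms are a finite-dimensional vector space over
$\CC(U)$, so finitely many $\Sigma_w$ already have this property. Their fibers over
a general point $u\in U$ then span $T_uU$.

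By generic smoothness, we can therefore find $n$ curves through $u$ with linearly
independent tangent vectors, belonging to families $\Phi_1,\ldots,\Phi_n$ among the
$\Phi_w$ which are smooth at the corresponding points. Let $(m_i,z_i)$ be a
holomorphic section of $\Phi_i$ near $u$ through the corresponding point. For $u'$
near $u$ and $s\in\CC$ small, put
\[
\psi_{i,s}(u')=\Phi_i\big(m_i(u'),\,z_i(u')+s\big).
\]
Then $\psi_{i,0}$ is the identity, and $u'$ and $\psi_{i,s}(u')$ lie on a common
member of $\Phi_i$. The map
\[
(u',s_1,\ldots,s_n)\longmapsto
\big(u',\ \psi_{n,s_n}\circ\cdots\circ\psi_{1,s_1}(u')\big)
\]
has invertible differential at $(u,0)$. Thus the set of pairs joined by a chain of
members of $\Phi_1,\ldots,\Phi_n$ contains a non-empty analytically open subset of
$U\times U$. This set is constructible, so it contains a dense Zariski open subset.
\end{proof}

\begin{thebibliography}{BCHM}

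\bibitem[Bi]{Bi}
C.~Birkar:
\emph{Singularities of linear systems and boundedness of Fano varieties},
Ann.\ of Math.~\textbf{193} (2021), 347--405.

\bibitem[BCHM]{BCHM}
C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan:
\emph{Existence of minimal models for varieties of log general type},
J.\ Amer.\ Math.\ Soc.~\textbf{23} (2010), 405--468.

\bibitem[BDPP]{BDPP}
S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell:
\emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of
negative Kodaira dimension},
J.\ Algebraic Geom.~\textbf{22} (2013), 201--248.

\bibitem[CT]{CT}
J.-C.~Chen and H.-H.~Tseng:
\emph{On rational curves relative to a divisor},
preprint, arXiv:2611.05809.

\bibitem[DHP]{DHP}
J.-P.~Demailly, C.~Hacon and M.~P\u aun:
\emph{Extension theorems, non-vanishing and the existence of good minimal models},
Acta Math.~\textbf{210} (2013), 203--259.

\bibitem[Go]{Go}
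Y.~Gongyo:
\emph{Remarks on the non-vanishing conjecture},
in: Algebraic geometry in East Asia, Taipei 2011,
Adv.\ Stud.\ Pure Math.~\textbf{65} (2015), 107--116.

\bibitem[GHK]{GHK}
M.~Gross, P.~Hacking and S.~Keel:
\emph{Mirror symmetry for log Calabi--Yau surfaces~I},
Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.~\textbf{122} (2015), 65--168.

\bibitem[HMX]{HMX}
C.~Hacon, J.~McKernan and C.~Xu:
\emph{ACC for log canonical thresholds},
Ann.\ of Math.~\textbf{180} (2014), 523--571.

\bibitem[HH]{HH}
D.~Harbater and J.~Hartmann:
\emph{Patching over fields},
Israel J.\ Math.~\textbf{176} (2010), 61--107.

\bibitem[Ke]{Ke}
S.~Kebekus:
\emph{Families of singular rational curves},
J.\ Algebraic Geom.~\textbf{11} (2002), 245--256.

\bibitem[KS]{KS}
S.~Kebekus and L.~Sol\'a Conde:
\emph{Existence of rational curves on algebraic varieties, minimal rational
tangents, and applications},
arXiv:math/0512487.

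\bibitem[KM]{KM}
S.~Keel and J.~McKernan:
\emph{Rational curves on quasi-projective surfaces},
Mem.\ Amer.\ Math.\ Soc.~\textbf{140} (1999), no.~669.

\bibitem[KY]{KY}
S.~Keel and T.Y.~Yu:
\emph{The Frobenius structure theorem for affine log Calabi--Yau varieties
containing a torus},
Ann.\ of Math.~\textbf{198} (2023), 419--536.

\bibitem[Ko]{Ko}
J.~Koll\'ar:
\emph{Rational curves on algebraic varieties},
Springer 1996.

\bibitem[Mc]{Mc}
M.~McLean:
\emph{Symplectic invariance of uniruled affine varieties and log Kodaira
dimension},
Duke Math.\ J.~\textbf{163} (2014), 1929--1964.

\bibitem[MM]{MM}
Y.~Miyaoka and S.~Mori:
\emph{A numerical criterion for uniruledness},
Ann.\ of Math.~\textbf{124} (1986), 65--69.

\bibitem[XX]{XX}
J.~Xu and Z.~Xu:
\emph{Very free curves on smooth open varieties},
preprint, arXiv:2612.40710.

\bibitem[Xu]{Xu}
Z.~Xu:
\emph{Free rational curves on singular Fano varieties},
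preprint, arXiv:2611.30137.

\end{thebibliography}
\end{document}
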